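\documentclass[a4paper]{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\ord}{\mathop{\rm ord}\nolimits}
\newcommand{\lct}{\mathop{\rm lct}\nolimits}
\newcommand{\Capa}{\mathop{\rm Cap}\nolimits}
\newcommand{\C}{\mathbb{C}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\begin{document}
\title{{\bf Growth of K\"{a}hler-Einstein volume forms\\ on weakly pseudoconvex domains}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
\noindent We determine the nontangential growth exponent of the complete
K\"{a}hler-Einstein volume form at every boundary point of a smoothly bounded
pseudoconvex domain in $\C^{n}$. It is twice a log canonical threshold attached
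to the defining function. No condition on the type of the point is needed.

The proof shows that the Bergman kernel has the same growth exponent. In
particular both exponents exist and depend only on the Taylor series of the
boundary.
\end{abstract}
\tableofcontents

\section{Introduction}

Let $\Omega$ be a bounded pseudoconvex domain in $\C^{n}$. By the theorems of
Cheng-Yau and Mok-Yau (\cite{c-y,m-y}), $\Omega$ carries a unique complete
K\"{a}hler-Einstein form $\omega_{E}=\sqrt{-1}\partial\bar{\partial}u$ with
\[
\det (u_{i\bar{j}})=e^{u}.
\]
We write $V=V_{\Omega}:=e^{u}$ for the density of its volume form.

A second invariant volume form on $\Omega$ has as its density the Bergman kernel
\[
K(x):=\sup\Big\{ |f(x)|^{2}\ ;\ f\in{\cal O}(\Omega),\ \int_{\Omega}|f|^{2}d\lambda =1\Big\},
\]
where $\lambda$ is the Lebesgue measure. It is an old problem to read off the
growth of $V$ and $K$ at a boundary point $p$ from the geometry of
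$\partial\Omega$. \vspace{3mm}

Let us recall what is known when $\partial\Omega$ is smooth. Let $d_{\Omega}$
be the distance to $\partial\Omega$. On a strictly pseudoconvex domain both
densities are comparable to $d_{\Omega}^{-(n+1)}$, and they have asymptotic
expansions (\cite{h,f,c-y,l-m}). At weakly pseudoconvex points of finite type,
the size of $K$ was found by Catlin for $n=2$ (\cite{c}) and by McNeal for convex
domains (\cite{mc}). Along nontangential directions both results are covered by
the following theorem.

\begin{theorem}(\cite{b-s-y}, see also \cite{d-h})\label{bsy}
Suppose that $p$ is an h-extendible boundary point of multitype
$(m_{1},\cdots ,m_{n})$, $m_{1}=1$. Then $K\cdot d_{\Omega}^{\sum 2/m_{j}}$ has a
positive finite nontangential limit at $p$. $\square$
\end{theorem}
Here h-extendibility means that a weighted homogeneous model of finite type
approximates $\Omega$ at $p$. For $n\geqq 3$ such a model need not exist, and
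Herbort found that logarithmic factors may then appear (\cite{he}). Beyond
Theorem \ref{bsy}, the exponent of $K$ has been computed for domains
$\{\mbox{Re}\,w+\varphi (z)<0\}$ by Kamimoto when $\varphi$ is torus invariant
(\cite{ka}), and by Chen and Lee when $\varphi$ is a sum of squared moduli of
holomorphic functions (\cite{c-l}). Less is known about $V$, apart from explicit
examples (\cite{bla}) and domains with bounded geometry, such as those with the
uniform squeezing property (\cite{ye}). To our knowledge, even the existence of
the growth exponent of $V$ or of $K$ was unknown at a general point of a real
analytic boundary. \vspace{3mm}

In this article we compute both exponents at every point of a smooth boundary.
Let $r$ be a smooth defining function of $\Omega$. By a {\bf test family} at $p$
we mean a germ of a holomorphic map
\[
\Phi (t,\theta ):(\C\times\C^{n},0)\longrightarrow\C^{n}
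\quad\mbox{with}\quad \Phi (0,\theta )\equiv p,\quad
\det\frac{\partial\Phi}{\partial\theta}\not\equiv 0 .
\]
For a germ of a smooth function $g(t,\theta )$, let $\ord_{t}g$ be the supremum
of the integers $k$ such that $g=O(|t|^{k})$ near the origin. We set
\begin{equation}\label{defc}
c_{p}:=\inf_{\Phi}\frac{\ord_{t}\det (\partial\Phi /\partial\theta )}{\ord_{t}(r\circ\Phi )},
\end{equation}
where $\Phi$ runs over the test families at $p$. This number depends neither on
$r$ nor on the local holomorphic coordinates. It is an analogue, for families of
curves, of D'Angelo's type (\cite{da}). If $r$ is replaced by an ideal of
holomorphic functions, (\ref{defc}) is the log canonical threshold of the ideal
(see Section \ref{final}, and compare \cite{mu}).

Our main result is the following.

\begin{theorem}\label{main}
Let $\Omega\subset\C^{n}$ be a bounded pseudoconvex domain with $C^{\infty}$
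boundary and let $p\in\partial\Omega$. Then
\[
\lim_{x\rightarrow p}\frac{\log V(x)}{-\log d_{\Omega}(x)}
=\lim_{x\rightarrow p}\frac{\log K(x)}{-\log d_{\Omega}(x)}=2c_{p}
\]
holds, where $x$ tends to $p$ nontangentially, i.e., $|x-p|/d_{\Omega}(x)$ stays
bounded. $\square$
\end{theorem}

\begin{corollary}\label{cor}
Let $\Omega$ and $p$ be as in Theorem \ref{main}.
\begin{enumerate}
\item The growth exponents of $V$ and $K$ at $p$ depend only on the Taylor series
of $r$ at $p$.
\item Suppose that $r=\mbox{\em Re}\,w+\sum_{j=1}^{l}|f_{j}(z)|^{2}$ near $p=0$,
where $f_{1},\cdots ,f_{l}$ generate a nonzero proper ideal
$\mathfrak{a}\subset{\cal O}_{\C^{n-1},0}$. Then the growth exponent of $V$ is
$2+\lct (\mathfrak{a})$. $\square$
\end{enumerate}
\end{corollary}

We pass between the two densities by the following inequality, which requires no
regularity of the boundary.

\begin{theorem}\label{comp}
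There is a constant $c(n)>0$ such that
\[
V\geqq c(n)\frac{K}{(2+\log^{+}K)^{n}}
\]
holds on every pseudoconvex domain in $\C^{n}$ of diameter at most $1$. $\square$
\end{theorem}

The upper estimate of $V$ is an easy consequence of the Schwarz lemma. Hence the
essential point is the lower estimate of $K$. By an inequality of B\l ocki it
suffices to bound the volume of a sublevel set of the pluricomplex Green
function. In Section \ref{chains} we show that each point of this set is joined
to $p$ by a bounded number of pieces of algebraic curves of bounded degree, which
almost lie in $\Omega$. This condition is semialgebraic in $\delta =d_{\Omega}(x)$,
so the chains may be expanded in Puiseux series in $\delta$. In Section
\ref{volume} we use pseudoconvexity to control these series for complex values
of $\delta$. This produces the test families.

Theorem \ref{main} concerns the exponent only. It does not determine the
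logarithmic factors, and these can be different for $V$ and $K$ (Remark
\ref{herbort}).

\section{Preliminaries}

In this section we collect the known results which we shall use. We normalize
$dd^{c}$ so that $(dd^{c}v)^{n}=\det (v_{i\bar{j}})d\lambda$. The unit disk is
denoted by $\Delta$. After a translation and a dilation, we assume throughout
that $p=0$ and $\mbox{diam}\,\Omega\leqq 1$.

\subsection{K\"{a}hler-Einstein volume forms}

The function $\log V$ is plurisubharmonic. On a smoothly bounded strictly
pseudoconvex domain it tends to $+\infty$ at the boundary. If such domains
$\Omega^{\prime}\Subset\Omega$ increase to $\Omega$, then $V_{\Omega^{\prime}}$
converges to $V_{\Omega}$ (\cite{c-y,m-y}). The Schwarz lemma for volume forms
(\cite{m-y}) gives
\begin{equation}\label{schwarz}
V(\psi (w))\cdot |\det\psi^{\prime}(w)|^{2}\leqq C(n)\,\lambda (P)^{-1}
\end{equation}
for every polydisk $P$ with center $w$ and every holomorphic map
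$\psi :P\longrightarrow\Omega$.

\subsection{Plurisubharmonic functions}\label{psh}

We use freely the comparison principle, the relative extremal function and the
capacity $\Capa$ of Bedford and Taylor (\cite{b-t}). We also need the following
facts.
\begin{enumerate}
\item[(P1)] (\cite{ko}) Let $B$ be a ball and let $0\leqq g\in L^{b}(B)$, $b>1$.
There is a plurisubharmonic $v\in C(\bar{B})$ with $v|_{\partial B}=0$ and
$(dd^{c}v)^{n}=g\,d\lambda$. For $s\geqq 0$ and $t>0$ it satisfies
$t^{n}\Capa (\{ v<-s-t\},B)\leqq\int_{\{ v<-s\}}g\,d\lambda$.
\item[(P2)] (\cite{ko,ze}) There are $C,\alpha >0$, depending only on $n$, such
that $\lambda (E)\leqq C\exp (-\alpha\Capa (E,B(0,2))^{-1/n})$ for every Borel
set $E\subset B(0,1)$.
\item[(P3)] (\cite{o-t}) For a bounded plurisubharmonic function $\varphi$ on
$\Omega$ and $w\in\Omega$, there is $f\in{\cal O}(\Omega )$ with
$|f(w)|^{2}=e^{\varphi (w)}$ and $\int_{\Omega}|f|^{2}e^{-\varphi}d\lambda\leqq C(n)$.
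\item[(P4)] (\cite{bl}) Let $G_{x}$ be the pluricomplex Green function of $\Omega$
with pole $x$. Then $K(x)\geqq e^{-2nT}/\lambda (\{ G_{x}<-T\})$ for every $T\geqq 0$.
\item[(P5)] (\cite{d-f}) If $\partial\Omega$ is smooth, there are $a\in (0,1]$
and a continuous plurisubharmonic function $\rho$ on $\Omega$ with
$C^{-1}|r|^{a}\leqq -\rho\leqq C|r|^{a}$.
\end{enumerate}

\subsection{Semialgebraic sets}\label{semi}

For the first two facts below we refer to \cite{b-c-r}.
\begin{enumerate}
\item[(S1)] Semialgebraic sets are stable under projections. In a semialgebraic
family of sets, the condition that two points lie in the same connected component
of a member is semialgebraic (by Hardt's triviality theorem).
\item[(S2)] A semialgebraic family of nonempty sets has a semialgebraic section.
A bounded semialgebraic function of $\delta >0$ is given for small $\delta$ by a
convergent algebraic power series in some $\delta^{1/k}$.
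\item[(S3)] (Hironaka; see \cite{at}) For a nonzero real polynomial ${\cal P}$ on
$\mathbb{R}^{l}$ there is a proper real analytic map $\pi$ from a manifold onto
$\mathbb{R}^{l}$, which is an isomorphism over $\{{\cal P}\neq 0\}$, such that
${\cal P}\circ\pi$ and the Jacobian of $\pi$ are monomials times units in
suitable local coordinates.
\end{enumerate}

\section{Estimates of K\"{a}hler-Einstein volume forms}

\subsection{Proof of Theorem \ref{comp}}

We use Ko\l odziej's capacity iteration (\cite{ko}), keeping track of the exponent.
We may assume that $\Omega\subset B(0,1)$. Fix $x\in\Omega$ and take
$f\in{\cal O}(\Omega )$ of norm $1$ with $|f(x)|^{2}=K(x)$. We set
\[
q:=2+\log^{+}K(x),\qquad g:=|f|^{2-2/q}\ \mbox{on}\ \Omega ,\qquad g:=0\ \mbox{outside}\ \Omega .
\]
Then $g$ has norm $1$ in $L^{q/(q-1)}$. Let $v$ be the solution in (P1) on
$B(0,2)$, and put $m(s):=\int_{\{ v<-qs\}}g\,d\lambda$. By H\"{o}lder's inequality,
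(P2) and (P1), we have $m(0)\leqq C$ and
\begin{align*}
m(s+t)&\leqq\lambda (\Omega\cap\{ v<-q(s+t)\})^{1/q}\\
&\leqq C\exp (-\alpha t\cdot m(s)^{-1/n})\leqq C^{\prime}t^{-2n}m(s)^{2},
\end{align*}
with constants depending only on $n$. Choose $T=T(n)$ with
$T^{2n}\geqq 4^{n}CC^{\prime}$, and let $s_{0}=0$, $s_{j+1}=s_{j}+2^{-j}T$.
Induction gives $m(s_{j})\leqq 4^{-nj}C$, so that $m(2T)=0$. By (P1) the open set
$\{ v<-q(2T+1)\}$ has capacity zero, hence it is empty.

Now consider
\[
w:=(1-1/q)\log |f|^{2}+v/q-n\log q .
\]
Since $v\leqq 0$, we have $(dd^{c}w)^{n}=q^{-n}g\,d\lambda\geqq e^{w}d\lambda$ on
$\{ f\neq 0\}$. Let $\Omega^{\prime}\Subset\Omega$ be smoothly bounded and strictly
pseudoconvex, and let $u^{\prime}=\log V_{\Omega^{\prime}}$. The open set
$\{ w>u^{\prime}\}$ is relatively compact in $\Omega^{\prime}\cap\{ f\neq 0\}$, and
$(dd^{c}w)^{n}\geqq (dd^{c}u^{\prime})^{n}$ on it. It is empty by the comparison
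principle. Letting $\Omega^{\prime}$ increase to $\Omega$, we obtain
\[
V(x)\geqq e^{w(x)}\geqq e^{-2T-1}q^{-n}K(x)^{1-1/q}\geqq e^{-2T-2}q^{-n}K(x).\quad\square
\]

\subsection{The upper estimate}

From now on $\partial\Omega$ is smooth. We fix $A\geqq 1$ and consider points
$x\in\Omega$ with
\[
|x|\leqq A\delta ,\qquad\mbox{where}\quad\delta :=d_{\Omega}(x).
\]
We put $\Lambda :=\log (1/\delta )$. All assertions are meant for sufficiently
small $\delta$, and the constants $C,c>0$ are independent of $x$.

\begin{lemma}\label{upper}
$\displaystyle\limsup_{\delta\rightarrow 0}\Lambda^{-1}\log V(x)\leqq 2c_{p}$ holds. $\square$
\end{lemma}
{\em Proof}. Let $\Phi$ be a test family, let
$e=\ord_{t}\det (\partial\Phi /\partial\theta )$, and let
$k\leqq\ord_{t}(r\circ\Phi )$ be a positive integer. Take a small polydisk $P$ whose
center $\theta_{0}$ is close to $0$ and is not a zero of the coefficient of
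$t^{e}$ in the determinant. Since $dr_{0}(x)=r(x)+O(\delta^{2})\leqq -c\delta$,
Taylor's formula gives
\[
r(x+\Phi (t,\theta ))\leqq C|t|^{k}-c\delta /2
\]
for small $t$ and $\theta\in P$. Hence $x+\Phi (t,P)\subset\Omega$ for
$|t|\leqq\tau :=(c^{\prime}\delta )^{1/k}$. By (\ref{schwarz}),
$V(x+\Phi (t,\theta_{0}))\leqq C\tau^{-2e}$ holds for $|t|=\tau$. The maximum
principle in $t$ gives $V(x)\leqq C\delta^{-2e/k}$. $\square$

\begin{remark}\label{herbort}
Suppose that $r=\mbox{\em Re}\,w+|z_{1}|^{6}+|z_{1}z_{2}|^{2}+|z_{2}|^{6}$ near $0$,
and let $x=(0,0,-\delta )$. Then $K(x)$ is comparable to $\delta^{-3}\Lambda^{-1}$
(\cite{he}). For real $\alpha$, the map
\[
(\xi ,\eta ,\tau )\longmapsto
\big(\delta^{1/4}e^{\sqrt{-1}\alpha +\xi},\ \tfrac{1}{2}\delta^{1/4}\eta e^{-\xi},\ -\delta +\tfrac{1}{2}\delta\tau\big)
\]
sends the polydisk of radii $(\Lambda /13,1,1)$ into $\Omega$. By (\ref{schwarz})
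and the maximum principle in $z_{1}$, we get $V(x)\leqq C\delta^{-3}\Lambda^{-2}$.
Thus the logarithm in Theorem \ref{comp} cannot be omitted, even at real analytic
points of finite type. $\square$
\end{remark}

\section{Chains of algebraic curves}\label{chains}

In this section we enclose a sublevel set of $G_{x}$ in a member of a
semialgebraic family. Fix a rational number $\varepsilon\in (0,1/8)$. Constants may
now depend on $\varepsilon$. Let $R$ be a Taylor polynomial of $r$ at $0$ of degree
at least $2/\varepsilon$, and set
\[
U_{\delta}:=\{ z\in\C^{n}\ ;\ |z|\leqq\delta^{\varepsilon},\ R(z)\leqq\delta\}.
\]
Since $|r-R|\leqq C\delta^{2}$ for $|z|\leqq\delta^{\varepsilon}$, we have
$r\leqq 2\delta$ on $U_{\delta}$.

\begin{definition}
A {\bf multidisk of complexity $\leqq N$} assigns to each $\zeta\in\C$ an unordered
$\mu$-tuple $\Gamma (\zeta )=\{ z^{1}(\zeta ),\cdots ,z^{\mu}(\zeta )\}$ of points of
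$\C^{n}$, where $\mu\leqq N$, in such a way that the coefficients of the form
\[
\prod_{j=1}^{\mu}\Big( X_{0}-\sum_{i=1}^{n}z_{i}^{j}(\zeta )X_{i}\Big)
\]
are polynomials in $\zeta$ of degree $\leqq N$. Its {\bf graph} is the algebraic
curve $\{ (\zeta ,z)\ ;\ z\in\Gamma (\zeta )\}$. $\square$
\end{definition}
Products of linear forms make up a Zariski closed set. Hence the multidisks with
given $\mu$ and $N$ are parametrized by a complex affine algebraic set.

\begin{definition}\label{link}
Two points $z,z^{\prime}\in\C^{n}$ are {\bf $(N,\delta )$-linked} if one of the
following holds.
\begin{enumerate}
\item $|z-z^{\prime}|\leqq N\delta$.
\item There is a multidisk $\Gamma$ of complexity $\leqq N$ such that
$\Gamma (\zeta )\subset U_{\delta}$ for $|\zeta |\leqq 1$, and such that some points
$(\zeta ,z)$, $(\zeta^{\prime},z^{\prime})$ lie in one connected component of the
part of its graph over the closed disk of radius $1/2$.
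\end{enumerate}
We denote by $H_{\delta}(N)$ the set of points which are joined to $0$ by a chain
of at most $N$ such links. $\square$
\end{definition}
The sets $H_{\delta}(N)$ increase with $\delta$ and $N$, and they lie in
$B(0,C_{N}\delta^{\varepsilon})$. For fixed $N$ they form a semialgebraic family
by (S1).

\begin{proposition}\label{enclose}
There is an integer $N$, independent of $x$, such that
\[
\{ G_{x}<-8\varepsilon\Lambda\}\subset H_{\delta}(N).\quad\square
\]
\end{proposition}

\subsection{An extremal function}

Let $h$ be the relative extremal function of $\bar{B}(x,\delta^{2})$ in $\Omega$,
i.e., the largest plurisubharmonic function $h\leqq 0$ with $h\leqq -1$ on this
ball. It is continuous on $\bar{\Omega}$ and vanishes on $\partial\Omega$. We set
\[
\Omega_{j}:=\{ h<-j\varepsilon\}\qquad (j=1,2,3,4).
\]

\begin{lemma}\label{extremal}\
\begin{enumerate}
\item $d_{\Omega}\geqq c\delta$ on $\Omega_{1}$, and the closed
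$\delta^{2}$-neighbourhood of $\Omega_{1}$ lies in $U_{\delta}$.
\item $\Omega_{4}$ is connected and contains $\{ G_{x}<-8\varepsilon\Lambda\}$.
\item $|h(z)-h(z^{\prime})|\leqq C\delta^{a}$ whenever $|z-z^{\prime}|\leqq\delta^{3}$.
\item $\int_{\Omega_{2}}(dd^{c}v)^{n}\leqq C\Lambda^{-n}$ for every plurisubharmonic
$v$ on $\Omega_{1}$ with $0\leqq v\leqq 1$. $\square$
\end{enumerate}
\end{lemma}
{\em Proof}. Comparing $h$ with a multiple of $\rho$ and with a logarithm, we get
\begin{equation}\label{barriers}
h\geqq -C(d_{\Omega}/\delta )^{a},\qquad 2\Lambda h(z)\geqq\log |z-x| .
\end{equation}
Hence $d_{\Omega}\geqq c\delta$ and $|z-x|<\delta^{2\varepsilon}$ on $\Omega_{1}$,
and 1 follows.

The second inequality in (\ref{barriers}) is an equality on
$\partial B(x,\delta^{2})$. So the function equal to $\log |z-x|$ in this ball and
to $2\Lambda h$ outside is plurisubharmonic, and it is at most $G_{x}$. This gives
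the inclusion in 2. If a component of $\Omega_{4}$ missed the ball, we could
replace $h$ by $-4\varepsilon$ on it, contrary to the maximality of $h$.

For 3 we use Walsh's translation argument (\cite{w}). Let $|\xi |\leqq\delta^{3}$.
Comparison with the extremal function in $B(x,\delta )$ gives
$h(z+\xi )\leqq -1+\delta$ for $z\in\bar{B}(x,\delta^{2})$. By (\ref{barriers}),
$h\geqq -C\delta^{a}$ where $d_{\Omega}<2\delta^{3}$; here we take $C\geqq 1$. Thus
$\max\{ h,h(\cdot +\xi )-C\delta^{a}\}$, extended by $h$ near the boundary, competes
in the definition of $h$. Hence it equals $h$.

Finally $\Omega_{2}\subset\{ h<\varepsilon v-2\varepsilon\}$, and $h=-\varepsilon$ on
$\partial\Omega_{1}$. By the comparison principle,
\[
\varepsilon^{n}\int_{\Omega_{2}}(dd^{c}v)^{n}\leqq\int_{\Omega}(dd^{c}h)^{n}
\leqq\Capa (\bar{B}(x,\delta^{2}),B(x,\delta ))=C\Lambda^{-n}.\quad\square
\]

\subsection{A finite map of bounded degree}

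The next lemma is a quantitative form of Bishop's construction of special analytic
polyhedra (\cite{bi}). The functions are obtained as in Demailly's approximation
theorem (\cite{de}).

\begin{lemma}\label{finite}
There are a holomorphic map $F:\Omega\longrightarrow\C^{n}$ and an open set $S$ with
$\Omega_{4}\subset S\subset\Omega_{2}$ such that
\begin{enumerate}
\item $|F|\leqq 1$ on $\Omega_{4}$, and $|F|+|dF|\leqq\delta^{-C}$ on $\Omega_{1}$,
\item $F:S\longrightarrow B(0,\delta^{-1})$ is proper of degree $\mu\leqq C$. $\square$
\end{enumerate}
\end{lemma}
{\em Proof}. Let $m$ be a large constant to be chosen, and put $W:=e^{m\Lambda h}$.
In this proof $C_{0},C_{1}$ depend only on $n$, and $\delta$ is small depending on
$m$. By Lemma \ref{extremal}, $W$ varies by a factor $1+o(1)$ on balls of radius
$\delta^{3}$.

Take a grid of closed cubes of side $\delta^{3n+4}$. Let $Q$ be the union of the
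cubes $Q_{j}$ which meet $\Omega_{3}$. Then $\Omega_{3}\subset Q\subset\Omega_{2}$,
and $h\geqq -3\varepsilon$ on $\partial Q$. By (P3) there is
$f_{j}\in{\cal O}(\Omega )$ with $|f_{j}|=W$ at the center of $Q_{j}$ and
$\int |f_{j}|^{2}W^{-2}d\lambda\leqq C(n)$. The Cauchy estimates on balls of radius
$\delta^{3}$ give
\[
|f_{j}|+|df_{j}|\leqq C(n)\delta^{-3n-3}W\quad\mbox{on}\ \Omega_{1}.
\]
In particular $|f_{j}|\geqq W/2$ on $Q_{j}$.

Let $F_{0}:=\sum_{j}f_{j}b_{j}$, where the $b_{j}$ are independent random vectors,
uniformly distributed in the unit ball of $\C^{n}$. For every choice we have
$|F_{0}|+|dF_{0}|\leqq\delta^{-C_{0}}W$ on $\Omega_{1}$. Let $0<\sigma <1$ and
$z\in Q_{j}$. Fixing all the vectors except $b_{j}$, we see that
$|F_{0}(z)|\leqq 2\sigma W(z)$ has probability at most $(4\sigma )^{2n}$. Since
$\partial Q$ consists of faces of real dimension $2n-1$, it has a
$\sigma\delta^{C_{0}}/4$-dense subset, dense to this extent in each face, with at
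most $\delta^{-C_{1}}\sigma^{-(2n-1)}$ points. Take $\sigma =\delta^{C_{1}+1}$. Then
for some choice of the $b_{j}$, we have $|F_{0}|>2\sigma W$ at all these points, and
hence $|F_{0}|\geqq\sigma W$ on $\partial Q$. Thus
\[
|F_{0}|\geqq\delta^{3m\varepsilon +C_{1}+1}\ \mbox{on}\ \partial Q,\qquad
|F_{0}|\leqq\delta^{4m\varepsilon -C_{0}}\ \mbox{on}\ \Omega_{4}.
\]
Choose $m$ with $m\varepsilon\geqq C_{0}+C_{1}+2$, and set
\[
F:=\delta^{C_{0}-4m\varepsilon}F_{0},\qquad
S:=\{ z\in\mbox{Int}\,Q\ ;\ |F(z)|<\delta^{-1}\}.
\]
Then 1 holds, and $|F|\geqq\delta^{-1}$ on $\partial Q$. So $F|_{S}$ is proper, hence a
finite branched covering of the ball. Its degree satisfies
\[
c(n)\mu\leqq\int_{S}(dd^{c}\log (1+|F|^{2}))^{n}\leqq C
\]
by Lemma \ref{extremal}, because $0\leqq\log (1+|F|^{2})\leqq C\Lambda$ on
$\Omega_{1}$. $\square$

\subsection{Proof of Proposition \ref{enclose}}

The image of $S\cap\{ |\det F^{\prime}|\leqq\delta\}$ has volume at most
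$C\delta^{2}$. Choose $y_{0}\in B(0,1)$ outside this image, and let
$w_{1},\cdots ,w_{\mu}\in S$ be its preimages.

\begin{lemma}\label{algebraic}
If $N$ is a sufficiently large constant, every $z_{0}\in\Omega_{4}$ is joined to
some $w_{i}$ by three $(N,\delta )$-links. $\square$
\end{lemma}
{\em Proof}. Let $y_{0}+\zeta y_{1}$, $|y_{1}|=1$, be a line through $F(z_{0})$. This
point corresponds to a value $|\zeta |\leqq 2$. Let $X$ be the normalization of the
preimage in $S$ of the disk $|\zeta |<\delta^{-1}/2$ in the line. Then $\zeta$ is a
branched covering of degree $\mu$ on $X$, and we have a holomorphic map
$z:X\longrightarrow\Omega_{2}$. The branch values of $\zeta$ are zeros of
\[
D(\zeta ):=\prod_{w\in S,\ F(w)=y_{0}+\zeta y_{1}}\det F^{\prime}(w),
\]
where the points are counted with multiplicity. We have $|D|\leqq\delta^{-C}$ and
$|D(0)|\geqq\delta^{\mu}$. By Jensen's formula, the number of zeros of $D$ in
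$|\zeta |\leqq\delta^{-1/2}$ is bounded by an integer $\beta$ independent of $x$
and $z_{0}$.

Put $\kappa :=1/(4\beta +4)$. One of the annuli $T<|\zeta |<T\delta^{-\kappa}$, with
$T=4\delta^{-j\kappa}$ and $0\leqq j\leqq\beta$, contains no zero of $D$. Replace
$\zeta$ by $\zeta /(2T)$ and restrict $X$ to
$|\zeta |<T_{1}:=\delta^{-\kappa}/2$. Now all the branch values lie in
$|\zeta |\leqq 1/2$. Moreover some component of the part of $X$ over
$|\zeta |\leqq 1/2$ contains a point mapped to $z_{0}$ and a point over $\zeta =0$.
The latter is mapped to some $w_{i}$.

We continue the covering without further branching to a covering
$\zeta :\hat{X}\longrightarrow\C$. Let $P(\zeta )$ be the monic polynomial with simple
zeros at the branch values. Fix an integer $M\geqq 3/\kappa$, and let
\[
\varphi :=\log |P|^{2}+(M+2)\log (1+|\zeta |^{2}).
\]
Take a cut-off function $\chi (\zeta )$ which is supported in $|\zeta |<T_{1}$, equals
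$1$ for $|\zeta |\leqq T_{1}/2$, and has $|d\chi |\leqq C/T_{1}$. On the Stein manifold
$\hat{X}\cap\{ P\neq 0\}$, H\"{o}rmander's estimate (\cite{h}) gives a
$\C^{n}$-valued solution of $\bar{\partial}v=z\,\bar{\partial}\chi$ with
\[
\int |v|^{2}e^{-\varphi}d\lambda (\zeta )\leqq
\int\frac{|z|^{2}|\chi_{\bar{\zeta}}|^{2}}{\varphi_{\zeta\bar{\zeta}}}e^{-\varphi}d\lambda (\zeta )
\leqq CT_{1}^{-2M}.
\]
At each zero of $P$ on $\hat{X}$ the form $d\zeta /P$ has a simple pole. So $v$ is
square integrable in a local coordinate there, and it extends holomorphically.
Hence $\tilde{z}:=\chi z-v$ is holomorphic on $\hat{X}$.

By the mean value inequality over $|\zeta |=1$ and the maximum principle,
\[
|\tilde{z}-z|\leqq CT_{1}^{-M}\leqq\delta^{2}\quad\mbox{over}\ |\zeta |\leqq 1 .
\]
Thus $\tilde{z}$ takes values in $U_{\delta}$ there. The mean value inequality also
gives $\tilde{z}=O(|\zeta |^{M+\beta +2})$ at infinity. Therefore the values of
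$\tilde{z}$ on the fibers of $\zeta$ form a multidisk of complexity
$\leqq\mu (M+\beta +2)$. It links two points which are within $\delta^{2}$ of $z_{0}$
and $w_{i}$ respectively. $\square$ \vspace{3mm}

Let $S_{i}$ be the set of the points of $\Omega_{4}$ which are joined to $w_{i}$ by
three links. These $\mu$ sets cover the connected set $\Omega_{4}$. Hence any two
nonempty ones are the ends of a sequence of at most $\mu$ of them in which
consecutive sets have distance less than $\delta$. So any two points of $\Omega_{4}$
are joined by at most $7\mu$ links. Since $x\in\Omega_{4}$ and $|x|\leqq A\delta$, we
obtain $\Omega_{4}\subset H_{\delta}(N)$ after enlarging $N$. By Lemma
\ref{extremal}, this proves Proposition \ref{enclose}. $\square$

\section{The volume of the set of chains}\label{volume}

In this section $\delta >0$ is a free parameter. We shall prove the following
estimate.

\begin{proposition}\label{vol}
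For every $N$ and every $s<2c_{p}$, we have $\lambda (H_{\delta}(N))=O(\delta^{s})$ as
$\delta\rightarrow 0$. $\square$
\end{proposition}

Two elementary remarks will be used repeatedly. First, let $\nu$ be the inner unit
normal at $0$. Then
\begin{equation}\label{push}
r(z+b\nu )\leqq r(z)-cb
\end{equation}
holds for $z$ near $0$ and small $b\geqq 0$. Second, let $z(t,w)$ be a holomorphic
map to $\C^{n}$ with $z(0,w)\equiv 0$. Taylor's formula for $r$ at $0$ gives, locally
uniformly in $w$,
\begin{equation}\label{expand}
r(z(t,w))=\sum_{j<k}p_{j}(t,w)+O(|t|^{k}).
\end{equation}
Here $p_{j}$ is a homogeneous polynomial of degree $j$ in $t,\bar{t}$, whose
coefficients are real analytic in $w$.

\subsection{Two lemmas of Hartogs type}

The first lemma is a simple case of the classical cross theorem (cf. \cite{j-p}).

\begin{lemma}\label{hartogs}
Let $0<s<1$ and let $\Psi :\{ s<|\xi |<2\}\times\Delta\longrightarrow\C^{n}$ be
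holomorphic. Suppose that $\Psi (\xi ,\sigma )\in\Omega$ whenever $|\xi |=1$ or $\sigma$
is real. Then $\Psi (\xi ,\sigma )\in\Omega$ whenever
$s^{1-2|\sigma |}<|\xi |\leqq 1$. $\square$
\end{lemma}
{\em Proof}. Let $\ell (\sigma )$ be the infimum of the numbers $l\geqq\log s$ such
that $\Psi (\xi ,\sigma )\in\Omega$ for $l<\log |\xi |\leqq 0$. This function is
negative and upper semicontinuous. Let $D\Subset\Delta$ be a disk, and let $g$ be a
polynomial with $\ell <\mbox{Re}\,g\leqq 0$ on $\partial D$. The analytic disks
\[
\bar{D}\ni\sigma\longmapsto\Psi (e^{\sqrt{-1}\alpha +bg(\sigma )},\sigma )
\qquad (\alpha\in\mathbb{R},\ 0\leqq b\leqq 1)
\]
have their boundaries in $\Omega$, and they lie in $\Omega$ for $b=0$. By the
continuity principle they all lie in $\Omega$. Hence $\ell\leqq\mbox{Re}\,g$ on $D$,
and $\ell$ is subharmonic.

We have $\ell =\log s$ on the real diameter. In each half disk, the harmonic measure
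of the semicircle at $\sigma$ is at most $2|\sigma |$. Therefore
$\ell (\sigma )\leqq (1-2|\sigma |)\log s$. $\square$

\begin{lemma}\label{node}
Let $z:\{ |\xi |<4,\ |\eta |<4\}\longrightarrow\C^{n}$ be a holomorphic map which
vanishes where $t:=\xi\eta$ does. Suppose that $r\circ z\leqq Ct^{k}$ wherever $t$ is
real, positive and small. If $r\circ z=O(|t|^{k})$ near each point of
$\{\eta =0,\ \xi\neq 0\}$, then the same holds near each point of
$\{\xi =0,\ \eta\neq 0\}$. $\square$
\end{lemma}
{\em Proof}. Let $\tau >0$ be small and put $L:=\log (1/\tau )$. Consider
\[
\Psi (\xi ,\sigma ):=z(\xi ,\tau e^{\sigma}/\xi )+C_{2}\tau^{k}\nu
\qquad (\tau <|\xi |<2,\ \sigma\in\Delta ).
\]
Here $t=\tau e^{\sigma}$. By (\ref{push}), the hypotheses of Lemma \ref{hartogs} hold
with $s=\tau$, provided that the constant $C_{2}$ is large. Hence
$\Psi (\xi ,\sigma )\in\Omega$ for $2\tau\leqq |\xi |\leqq 1$ and $|\sigma |<1/(4L)$.

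The function $-\rho (\Psi (\xi ,0))$ is positive and superharmonic. Its mean over the
circle $|\xi |=b$ is thus a positive concave function of $\log b$ for $\tau <b<2$.
This mean is $O(\tau^{ka})$ at $b=1$, so it is $O(L\tau^{ka})$ for every $b\leqq 1$.
Write $\xi =\tau /y$, and let $\langle\ \rangle$ denote the average over
\[
1/4\leqq |y|\leqq 1/2,\qquad |\sigma |<1/(4L).
\]
Superharmonicity in $\sigma$ gives $\langle -\rho\circ\Psi\rangle\leqq CL\tau^{ka}$.
By (P5) and $|r\circ z|\leqq |r\circ\Psi |+C\tau^{k}$, we obtain
\begin{equation}\label{average}
\langle |r\circ z|^{a}\rangle\leqq CL\tau^{ka}.
\end{equation}

Suppose that the conclusion fails. Apply (\ref{expand}) in the coordinates
$(t,\eta )$, and let $j<k$ be the least index with $p_{j}\not\equiv 0$. On the above
set we have
\[
r\circ z=\tau^{j}\phi (y,\sigma )+O(\tau^{j+1}),\qquad
\phi (y,\sigma ):=p_{j}(e^{\sigma},ye^{\sigma}).
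\]
The real analytic function $\phi$ does not vanish identically. If $l$ is its order of
vanishing along $\sigma =0$, then $\langle |\phi |^{a}\rangle\geqq cL^{-la}$. Hence
$\langle |r\circ z|^{a}\rangle\geqq c^{\prime}L^{-la}\tau^{ja}$ for small $\tau$. This
contradicts (\ref{average}). $\square$

\subsection{Arcs in the set of chains}

Let $\gamma :(\C ,0)\longrightarrow (\C^{n},0)$ be a holomorphic germ in the variable
$t$, where $\delta =t^{k}$. We call $\gamma$ {\bf good} if $r(\gamma (t))=O(|t|^{k})$
for {\em complex} $t\rightarrow 0$. This property does not change when $t$ is replaced
by a root of $t$, and $k$ by the corresponding multiple.

\begin{lemma}\label{good}
If $\gamma (t)\in H_{t^{k}}(N)$ for all small $t>0$, then $\gamma$ is good. $\square$
\end{lemma}
{\em Proof}. Discarding the terms of degree greater than $k$ and replacing $N$ by
$N+1$, we may assume that $\gamma$ is a polynomial. By (S2) we may choose the chain
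from $0$ to $\gamma (t)$, with all its multidisks and marked points,
semialgebraically in $t$. Its combinatorial type is constant for small $t$, and all
these data are bounded. After replacing $t$ by a root, they are given by convergent
algebraic power series in $t$.

The vertices of the chain are now germs through $0$, and the first one is good. It
suffices to show that goodness passes along each link. Across a link of the first
kind the two germs agree modulo $t^{k}$, so this is clear.

Consider a link of the second kind, with multidisks $\Gamma_{t}$. They are defined
also for small complex $t$, because their parameter space is a complex algebraic set.
We normalize and compactify their graphs, and we apply the semistable reduction
theorem (\cite{kkms}). After replacing $t$ by a further root and shrinking the
$t$-disk, we obtain a smooth surface $Y$, possibly disconnected, with the following
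properties.
\begin{enumerate}
\item $Y$ is proper over the $t$-disk, and the fiber $Y_{0}$ is reduced with normal
crossings.
\item $\zeta$ is a morphism from $Y$ to $\mathbb{P}^{1}$.
\item For $t\neq 0$, the map $(\zeta ,z)$ sends $Y_{t}\cap\{\zeta\neq\infty\}$ onto the
graph of $\Gamma_{t}$. The preimages of the singular points and of the two marked
points of the graph are given by finitely many sections of $Y$.
\end{enumerate}
The coordinates of $z$ are integral over $\C\{ t\}[\zeta ]$. Hence $z$ is holomorphic on
$Y^{\circ}:=\{ |\zeta |<1\}$. On the part of $Y^{\circ}$ where $t>0$, we have
$|z|\leqq t^{k\varepsilon}$ and $r\circ z\leqq 2t^{k}$. Every point of
$Y_{0}\cap Y^{\circ}$ is a limit of points of this part, so $z$ vanishes on
$Y_{0}\cap Y^{\circ}$.

For small $t>0$, the two marked points are joined by a sequence of the sections in 3,
in which consecutive members either have the same image at $t$ or meet the same
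component of $Y_{t}\cap\{ |\zeta |\leqq 1/2\}$. The same pattern occurs for a sequence
$t_{i}\downarrow 0$. Sections with the same image at all the $t_{i}$ define the same
germ. So we are reduced to two sections $s_{0},s_{1}$ which meet one component of
$Y_{t_{i}}\cap\{ |\zeta |\leqq 1/2\}$ for each $i$, where $z\circ s_{0}$ is good.

Call a smooth point of $Y_{0}\cap Y^{\circ}$ good if $r\circ z=O(|t|^{k})$ on a
neighbourhood of it in $Y$. A section meets $Y_{0}$ at a smooth point. Blow up the
point $s_{0}(0)$ successively $k$ times. This preserves the properties above. Near the
new point $s_{0}(0)$ we have $z=z(s_{0}(t))+O(|t|^{k})$, so this point is good.

By (\ref{expand}) and real analyticity, goodness is locally constant on the smooth part
of $Y_{0}\cap Y^{\circ}$. Near a node, $t$ is a positive multiple of $\xi\eta$ in
suitable coordinates. By Lemma \ref{node}, one branch is good if and only if the other
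is. Hence goodness is constant on the smooth points of each connected component of
$Y_{0}\cap Y^{\circ}$.

A Hausdorff limit of the components which join $s_{0}(t_{i})$ to $s_{1}(t_{i})$ is a
connected subset of $Y_{0}\cap\{ |\zeta |\leqq 1/2\}$. It contains $s_{0}(0)$ and
$s_{1}(0)$. Therefore $s_{1}(0)$ is good, and so is $z\circ s_{1}$. $\square$

\begin{lemma}\label{complexify}
Let $\Phi (t,\theta ):(\C\times\C^{l},0)\longrightarrow\C^{n}$ be holomorphic with
$\Phi (0,\theta )\equiv 0$. If $\Phi (\cdot ,\theta )$ is good for every small real
$\theta$, then $\ord_{t}(r\circ\Phi )\geqq k$. $\square$
\end{lemma}
{\em Proof}. We may assume that $k\geqq 2$. By (\ref{expand}),
$|r\circ\Phi |\leqq C|t|^{k}$ holds uniformly for small real $\theta$. Let
$\theta^{\prime},\theta^{\prime\prime}$ be small real vectors, let $\tau >0$ be small,
and set
\[
\Psi (\xi ,\sigma ):=\Phi (\tau^{k}/\xi ,\ \theta^{\prime}+\sigma\theta^{\prime\prime})+C_{2}\tau^{k}\nu .
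\]
For $|\xi |=1$ the first term is $O(\tau^{k})$. Hence by (\ref{push}), Lemma
\ref{hartogs} applies with $s=\tau^{k-1}$ when $C_{2}$ is large. Take
$\sigma =\sqrt{-1}/(2k^{2})$ and $\theta =\theta^{\prime}+\sigma\theta^{\prime\prime}$.
We find that
\[
\Phi (t,\theta )+C_{2}\tau^{k}\nu\in\Omega\qquad\mbox{for}\quad |t|\leqq\tau^{1+1/k},
\]
the range $|t|\leqq\tau^{k}$ being covered directly by (\ref{push}). Since $-\rho$ is
superharmonic on this disk, the mean of $|r(\Phi (t,\theta ))|^{a}$ over
$|t|=\tau^{1+1/k}$ is $O(\tau^{ka})$.

Suppose that $j\leqq k-1$ is the least index with $p_{j}(\cdot ,\theta )\not\equiv 0$ in
(\ref{expand}). Then this mean is at least $c\tau^{ja(1+1/k)}$. This is impossible,
since $j(1+1/k)<k$. The points $\theta$ considered here fill a neighbourhood of $0$ in
$\C^{l}$, and the lemma follows. $\square$

\subsection{Proof of Proposition \ref{vol}}

Let $H:=\{ (z,\delta )\ ;\ 0<\delta <1,\ z\in H_{\delta}(N)\}$. This is a bounded
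semialgebraic subset of $\mathbb{R}^{2n+1}$. Since $H_{\delta}(N)$ increases with
$\delta$, it suffices to show that
\begin{equation}\label{integral}
\int_{H}\delta^{-1-s}d\lambda (z)\,d\delta <\infty .
\end{equation}
Apply (S3) to the product of $\delta$ and the nonzero polynomials which describe $H$.
Each factor becomes locally a monomial times a unit. So, up to a null set,
$\pi^{-1}(H)$ is covered by finitely many open orthants in coordinate cubes, each of
which is mapped into $H$. On such an orthant we write
\[
\delta =\mbox{unit}\cdot\prod y_{i}^{k_{i}},\qquad
\mbox{Jac}\,\pi =\mbox{unit}\cdot\prod y_{i}^{j_{i}}.
\]
We have to prove that $j_{i}+1-k_{i}>sk_{i}$ whenever $k:=k_{i}$ is positive.

At an interior point of the face $y_{i}=0$, choose real analytic coordinates
$(t,\theta )\in\mathbb{R}\times\mathbb{R}^{2n}$ in which the orthant is $t>0$ and
\[
\pi (t,\theta )=(\Phi (t,\theta ),t^{k}).
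\]
Then $\Phi (0,\theta )\equiv 0$, and the real Jacobian of $\Phi$ with respect to $\theta$
vanishes to the exact order $e:=j_{i}+1-k$ along $t=0$. Extend $\Phi$ to a holomorphic
map $(\C\times\C^{2n},0)\longrightarrow\C^{n}$. By Lemmas \ref{good} and
\ref{complexify}, we have $\ord_{t}(r\circ\Phi )\geqq k$.

Consider an $n\times n$ minor of $\partial\Phi /\partial\theta$ which does not vanish
identically. Giving general small values to the other $n$ variables, we obtain a test
family. By (\ref{defc}), the minor vanishes to order at least $c_{p}k$ along $t=0$.

For real $(t,\theta )$, the real Jacobian is a constant multiple of the determinant
whose rows are those of $\partial\Phi /\partial\theta$ and their conjugates. By the
Laplace expansion, it is a linear combination of products of one minor with the
conjugate of another. Hence $e\geqq 2c_{p}k>sk$. This proves (\ref{integral}). $\square$

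\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}\label{final}

{\em Proof of Theorem \ref{main}}. Let $s<2c_{p}$ and let $\varepsilon\in (0,1/8)$ be
rational. By (P4) and Propositions \ref{enclose} and \ref{vol},
\[
K(x)\geqq\frac{\delta^{16n\varepsilon}}{\lambda (H_{\delta}(N))}\geqq c\,\delta^{-s+16n\varepsilon}
\]
holds. Hence $\liminf\Lambda^{-1}\log K(x)\geqq 2c_{p}$. Since
$B(x,\delta )\subset\Omega$, we have $K(x)\leqq C\delta^{-2n}$. So Theorem \ref{comp} gives
$K(x)\leqq C\Lambda^{n}V(x)$. Together with Lemma \ref{upper}, this shows that
$\Lambda^{-1}\log K(x)$ and $\Lambda^{-1}\log V(x)$ both converge to $2c_{p}$.
$\square$ \vspace{3mm}

\noindent{\em Proof of Corollary \ref{cor}}. By (\ref{expand}), $\ord_{t}(r\circ\Phi )$
depends only on the Taylor series of $r$. This proves the first assertion.

For the second, let $\mathfrak{b}:=(w)+\mathfrak{a}^{2}\subset{\cal O}_{\C^{n},0}$. Along a
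test family, $\mbox{Re}\,w$ consists of pure powers of $t$ and $\bar{t}$, while
$\sum |f_{j}|^{2}$ consists of mixed terms. They cannot cancel, so
$\ord_{t}(r\circ\Phi )=\ord_{t}\Phi^{*}\mathfrak{b}$.

Take a log resolution of $\mathfrak{b}$. In coordinates $y$ centered at a point over $0$,
let $\mathfrak{b}$ be generated by $\prod y_{i}^{m_{i}}$, and let the Jacobian of the
resolution be a unit times $\prod y_{i}^{A_{i}-1}$. Then $\lct (\mathfrak{b})$ is the least
ratio $A_{i}/m_{i}$ which occurs at such points.

A test family lifts to the resolution near a general point of $t=0$. There $y_{i}$ is a
unit times $t^{b_{i}}$, and its derivatives in $\theta$ are divisible by $t^{b_{i}}$. Hence
the ratio in (\ref{defc}) is at least
$\sum b_{i}A_{i}/\sum b_{i}m_{i}\geqq\lct (\mathfrak{b})$. Conversely, the test families
given by $y_{i}=t^{b_{i}}e^{\theta_{i}}$, $b_{i}\geqq 1$, have exactly the ratio
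$\sum b_{i}A_{i}/\sum b_{i}m_{i}$. Letting one $b_{i}$ tend to infinity, we conclude that
$c_{p}=\lct (\mathfrak{b})$.

Finally, thresholds are additive for sums of ideals in separate variables (\cite{d-k}).
Therefore $2c_{p}=2(1+\frac{1}{2}\lct (\mathfrak{a}))=2+\lct (\mathfrak{a})$. $\square$

\end{document}
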